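\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noadjust]{cite}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\Erdos}{Erd\H{o}s}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ans}{\operatorname{ans}}
\newcommand{\ex}{\texttt{ex}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Unconditional Lower Bounds for Fast Distance Oracles\\ and Low-Hop Spanners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The distances of an $n$-node graph can be stored with stretch $2k-1$ in roughly $n^{1+1/k}$ space.
The standard proof that this is optimal assumes the \emph{girth conjecture} of \Erdos{}.
We show without any conjecture that the tradeoff is asymptotically optimal for fast oracles whose answers are realized by walks in the graph.
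If an oracle of stretch $2k-1$ reads $\tau$ memory cells per query and returns either a path or the weight of a walk, then it needs
$$\Omega\left( n^{1+1/(k+\tau)} / \log^4 n\right)$$
bits, however its memory is encoded.
For $\tau = o(k)$ the exponent is $1+(1-o(1))/k$, which matches the known upper bounds including the coefficient of $1/k$.
We deduce asymptotically optimal exponents for metric spanners of hop-diameter $o(k)$ and for distance labels that return walk weights.
The proof applies cell sampling to a random graph, and it does not use graphs of high girth.
\end{abstract}

\section{Introduction}

\subsection{Distance Oracles and the Girth Conjecture}

A \emph{$t$-spanner} of a graph is a subgraph that preserves all distances up to a factor $t$, called the \emph{stretch}.
A \emph{distance oracle} is the data structure analogue of a spanner.
We study oracles in the cell probe model, where computation is free and only memory accesses are charged.

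\begin{definition}[Distance Oracles]
An oracle with $S$ cells, word size $w$, and $\tau$ probes encodes each graph $G$ on the node set $[n]$ as an array of $S$ strings of $w$ bits.
Given nodes $u \ne v$, a query algorithm that does not depend on $G$ adaptively reads at most $\tau$ cells and returns an answer.
It returns $\infty$ if $u,v$ are disconnected.
The oracle is
\begin{itemize}
\item \textbf{walk-valued} with stretch $t$ if, for connected $u,v$, the answer is the weight of some $u \leadsto v$ walk in $G$ and is at most $t \cdot \dist_G(u,v)$;
\item \textbf{path-reporting} with stretch $t$ if, for connected $u,v$, the answer is a $u \leadsto v$ path in $G$ of weight at most $t\cdot \dist_G(u,v)$.\footnote{Reporting a long path may take many probes. Our lower bounds use the limit $\tau$ only for queries in which $u,v$ are adjacent.}
\end{itemize}
\end{definition}

A walk-valued oracle outputs only a number, and need not be able to find the walk.
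The basic example is due to Thorup and Zwick.

\begin{theorem}[\cite{TZ05}] \label{thm:tz}
For all positive integers $n,k$, there is a walk-valued oracle of stretch $2k-1$ for $n$-node weighted graphs that uses $O(kn^{1+1/k})$ words and $O(k)$ probes.
\end{theorem}

Its answers have the form $\dist_G(u,z)+\dist_G(z,v)$.
Wulff-Nilsen \cite{WN13} found such an answer in $O(\log k)$ time, and Chechik \cite{Chechik14} obtained the same stretch and size with constant query time.

The matching lower bound is a counting argument \cite{Matousek96,TZ05}.
Let $\ex(n,C_{\le 2k})$ be the largest size of an $n$-node graph of girth greater than $2k$.
An oracle of stretch $2k-1$ distinguishes all subgraphs of such a graph, so it needs $\ex(n,C_{\le 2k})$ bits.
The \emph{girth conjecture} \cite{Erdos64} asserts that this quantity is $\Omega(n^{1+1/k})$, but it is known only for $k \in \{1,2,3,5\}$.
For large $k$, the construction of Lazebnik, Ustimenko, and Woldar \cite{LUW95} has exponent $1+(2/3+o(1))/k$.
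Two recent preprints \cite{G32,G85} construct regular graphs of larger girth, whose parameters correspond to the coefficients $3/4$ and $4/5$ in place of $2/3$.

No argument about space alone can avoid this problem.
The greedy $(2k-1)$-spanner has at most $\ex(n,C_{\le 2k})$ edges \cite{ADDJS93}, and an oracle with unlimited query time can simply store it.

\subsection{Lower Bounds Without the Girth Conjecture}

It is therefore natural to ask which additional requirements make the exponent $1+1/k$ provably necessary.
Bodwin and Lopez \cite{BL26} recently identified one.
They proved that $\Omega(n^{1+1/k})$ edges are needed by a $(2k-1)$-spanner that must survive the failure of an arbitrary matching, and they gave a corresponding bound for fault sets of any maximum degree.
Their graphs have many short cycles, and the faults serve to destroy those through a given edge.
Their argument thus does not apply when nothing fails.

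The requirement that we consider is \emph{fast queries}.
The closest earlier result is the following.

\begin{theorem}[Sommer, Verbin, and Yu \cite{SVY09}, informal]
An oracle with stretch $t$, logarithmic word size, and $\tau$ probes needs space $n^{1+\Omega(1/(t\tau))}/\log n$.
\end{theorem}

This theorem holds even for sparse graphs, and it allows arbitrary distance estimates.
On general graphs, however, it does not determine the constant in the exponent even when $\tau = O(1)$.
This leaves open whether a fast oracle of the Thorup--Zwick kind could use space, say, $n^{1+0.9/k}$ for all large $k$.

\subsection{Our Results}

We show that it cannot.
In our bound the stretch and the number of probes are added, rather than multiplied.

\begin{theorem}[Main Result] \label{thm:main}
Let $n$ be sufficiently large, and let $t,\tau,w$ be positive integers with $\tau w \le n$.
Every walk-valued oracle of stretch $t$ for $n$-node graphs with weights in $\{1,\dots,n^5\}$, having $S$ cells, word size $w$, and $\tau$ probes, satisfies
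$$Sw \ge \Omega\left( \frac{n^{1+2/(t+2\tau)}}{\log^4 n}\right).$$
The same bound holds for path-reporting oracles for unweighted graphs.
The implicit constant and the threshold on $n$ are absolute.
\end{theorem}

For $t=2k-1$, the exponent is at least $1+1/(k+\tau)$.
Together with \cite{WN13}, this shows that the optimal space exponent of walk-valued oracles is
$$1+\frac{1-o(1)}{k} \qquad (k \to \infty)$$
for every probe bound between $C\log k$ and $o(k)$, where $C$ is a suitable constant.
So an asymptotic improvement to the Thorup--Zwick exponent would need $\Omega(k)$ probes, \emph{even if the girth conjecture is false}.

Our proof only needs each answer to be certified by $\tau$ cells, regardless of how long it takes to find them.
For this reason it also applies to combinatorial objects.
A \emph{$\beta$-hop $t$-spanner} of a finite metric is a graph on its points, with edges weighted by their distances, in which every pair is joined by a path of at most $\beta$ edges and stretch at most $t$.
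A \emph{distance labeling} assigns a string to each node, and answers a query from the strings of its two nodes.

\begin{corollary} \label{cor:apps}
The following hold for all positive integers $k,\beta$ and all sufficiently large $n$.
\begin{enumerate}
\item \textbf{(Low-hop spanners.)} There is an $n$-point metric for which every $\beta$-hop $(2k-1)$-spanner has $\Omega(n^{1+1/(k+\beta)}/\log^5 n)$ edges.

\item \textbf{(Labels.)} Every walk-valued distance labeling of stretch $2k-1$ for $n$-node graphs with weights in $\{1,\dots,n^5\}$ uses a label of $\Omega(n^{1/(k+2)}/\log^4 n)$ bits.

\item \textbf{(Spanners made of trees.)} There is an $n$-node weighted graph with the following property.
Suppose that a family of its subtrees provides, for each edge, a walk between its endpoints of at most $2k-1$ times its weight that is a concatenation of at most $\beta$ tree paths.
Then the trees have $\Omega(n^{1+1/(k+2\beta)}/\log^6 n)$ nodes in total.
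\end{enumerate}
\end{corollary}

The construction of \cite{TZ05} gives all three objects with $1/k$ in the exponent, using two hops in the first case and one tree path in the third.
Hence, for $\beta=o(k)$, each bound has the optimal coefficient of $1/k$.

These results have limits.
They say nothing about the girth conjecture itself, or about spanners with unrestricted paths.
For fixed $k$ they give $1/(k+\tau)$ rather than $1/k$.
They also do not cover oracles that may return arbitrary numbers, such as rounded estimates, or spanners that use Steiner points.

The proof takes a random graph of average degree $D \approx n^{2/(t+2\tau)}$ and supposes that the memory is much smaller than $nD$ bits.
Such a memory cannot predict where the edges are.
To certify a short walk for every edge, it must therefore certify one for half of \emph{all} node pairs.
We then keep a random $1/D$ fraction of the cells, which still certifies about $n^2/D^\tau$ pairs.
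This sample holds only $O(n)$ bits, and we show that all of its walks must then fit in a subgraph with $O(tn)$ edges.
In so sparse a subgraph, the number of walks grows by about $\sqrt D$ per step, rather than $D$.
Comparing $n^2/D^\tau$ to $nD^{t/2}$ proves the theorem.
This square root supplies the factor of two in the exponent for which one normally needs the girth conjecture.

Keeping a random set of cells is the \emph{cell sampling} method \cite{Siegel04,PTW10,Larsen12}, and certificates for data structures were studied by Wang and Yin \cite{WY14}.
We also use a standard passage from edge densities to eigenvalues (cf.\ \cite{BN04,BL06}), which we prove in the form needed.

\section{Proof of Main Result}

\subsection{Certificates and Construction of the Hard Graph}

We first define the more general object to which the lower bound applies.
A \emph{fragment} is a set of cells, that is, of pairs in $[S]\times\{0,1\}^w$ with distinct addresses in $[S]$.
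A \emph{memory} is a fragment with $S$ cells.

\begin{definition}[Certificate Schemes]
A certificate scheme assigns a memory $\mu$ to each input graph on $[n]$.
It has one fixed \emph{verifier}, which receives an unordered pair $\{u,v\}$ and a fragment $\sigma$ of at most $\tau$ cells, and either rejects or outputs an \emph{answer}.
There are two types.
\begin{itemize}
\item In a \textbf{numerical scheme}, inputs have edge weights $\omega(e) \in \{1,\dots,n^5\}$. An answer is a number, which is also called its \emph{value}.
\item In a \textbf{path scheme}, all weights $\omega(e)$ equal $1$. An answer is a $u \leadsto v$ path in the complete graph on $[n]$, and its \emph{value} is its number of edges.
\end{itemize}
For each input $G$ with memory $\mu$, we require:
\begin{itemize}
\item \textbf{(Soundness.)} Every answer for $\{u,v\}$ obtained from some $\sigma\subseteq\mu$ is the weight of a $u\leadsto v$ walk in $G$ (numerical type), or is a path in $G$ (path type).
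\item \textbf{(Completeness.)} For every edge $e \in E(G)$, some $\sigma\subseteq\mu$ yields an answer for $e$ of value at most $t\cdot\omega(e)$.
\end{itemize}
\end{definition}

An oracle as in Theorem \ref{thm:main} gives a certificate scheme with the same parameters.
The verifier runs the query algorithm, and rejects if it asks for an address missing from $\sigma$ or returns $\infty$.

For the rest of the proof, fix a certificate scheme with $\tau w\le n$, and set
$$x := n^{2/(t+2\tau)}, \qquad D := \frac{x}{1280^2 \ln^4 n}.$$
We will prove that $Sw > nD/8$.

If $D<1$, this is immediate.
Indeed, consider the $2^{\lfloor n/2\rfloor}$ subgraphs of a fixed maximum matching on $[n]$, with unit weights.
A matched pair has an answer from some $\sigma \subseteq \mu$ exactly when it is an edge.
These graphs therefore have distinct memories, and $Sw\ge\lfloor n/2\rfloor$.
So we assume from now on, towards a contradiction, that
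\begin{equation} \label{eq:assume}
D\ge 1 \qquad\text{and}\qquad Sw\le nD/8.
\end{equation}
Since $D \ge 1$ we have $x\ge e^2$, and hence $t\le\ln n$.
We use the following objects.

\begin{itemize}
\item \textbf{(The graph.)} Let $G$ contain each pair of nodes as an edge independently with probability $p:=D/n$.
Since $t+2\tau\ge3$, we have $p\le n^{-1/3}$.

\item \textbf{(The weights.)} For a numerical scheme, let $B:=2n^4$ and $W:=tB$.
Weights will be chosen in Lemma \ref{lem:support} from $\{W,\dots,W+B-1\}$, so they are at most $n^5$.
For a path scheme, let $W:=1$.

\item \textbf{(The answers of a fragment.)} Let $Z$ be any fragment, not necessarily part of the memory of an input.
Let $\ans_Z(u,v)$ be an answer of least value that the verifier gives for $\{u,v\}$ on some $\sigma\subseteq Z$, if there is one.
Ties are broken by a fixed rule.

\item \textbf{(The covered pairs.)} We say that $Z$ \emph{covers} $\{u,v\}$ if $\ans_Z(u,v)$ exists and has value less than $(t+1)W$.
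Let $R(Z)$ be the set of covered pairs.

\item \textbf{(The small fragments.)} A fragment is \emph{small} if it has at most $j:=\lfloor \tau+2S/D\rfloor$ cells.
\end{itemize}

Both $\ans_Z$ and $R(Z)$ are determined by $Z$, with no reference to $G$.
The threshold $(t+1)W$ is chosen for two reasons.
A walk of smaller weight has at most $t$ edges.
Also, every permitted weight satisfies $t\cdot\omega(e)<(t+1)W$, so completeness gives
\begin{equation} \label{eq:edgescovered}
E(G)\subseteq R(\mu)
\end{equation}
for the memory $\mu$ of $G$ under any permitted choice of weights.

\begin{lemma}[Number of Small Fragments] \label{lem:count}
There are at most $n^{4n}$ small fragments.
\end{lemma}
\begin{proof}
By \eqref{eq:assume}, we have $jw\le \tau w+2Sw/D\le 2n$ and $2S+1\le n^2$.
The number of small fragments is therefore at most
$(S2^w+1)^j\le (2S+1)^{jw}\le n^{4n}$.
\end{proof}

For node sets $X,Y$, which may overlap, let $e_G(X,Y)$ count the ordered pairs $(u,v)\in X\times Y$ that are adjacent in $G$.
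In a path scheme, let $E_Z$ be the set of all edges on the paths $\ans_Z(u,v)$ for $\{u,v\}\in R(Z)$.

\begin{lemma}[Properties of $G$] \label{lem:graph}
With probability $1-o(1)$, all of the following hold.
\begin{enumerate}
\item Every node has degree at most $\Delta:=9D\ln n$.
\item For all node sets $X,Y$, we have $e_G(X,Y)\le 12p|X||Y|+16\max\{|X|,|Y|\}\ln n$.
\item Every memory $\mu$ with $E(G)\subseteq R(\mu)$ has $|R(\mu)|>\frac12\binom n2$.
\item In the case of a path scheme, every small fragment $Z$ with $E_Z\subseteq E(G)$ has $|E_Z|<15n$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the Chernoff bound in the form $\Pr[\xi\ge a]\le 2^{-a}$, valid for a binomial variable $\xi$ and $a\ge6\mathbb{E}[\xi]$.
\begin{enumerate}
\item A given degree exceeds $6D+3\ln n\le\Delta$ with probability at most $2^{-3\ln n}\le n^{-2}$.
Take a union bound over the nodes.

\item Fix nonempty $X,Y$, and let $b:=\max\{|X|,|Y|\}$.
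The number $\xi$ of edges with one end in $X$ and the other in $Y$ is binomial with mean at most $p|X||Y|$, and $e_G(X,Y)\le2\xi$.
We have
$$\Pr\big[\xi\ge 6p|X||Y|+8b\ln n\big]\le 2^{-8b\ln n}\le n^{-5b}.$$
There are at most $(n+1)^{2b}\le n^{3b}$ choices of $(X,Y)$ for each $b$, and $\sum_{b\ge1}n^{-2b}=o(1)$.

\item Fix a memory $\mu$ with $|R(\mu)|\le\frac12\binom n2$.
The probability that no uncovered pair is an edge is at most
$(1-p)^{n(n-1)/4}\le e^{-D(n-1)/4}$.
By \eqref{eq:assume} there are $2^{Sw}\le e^{nD/8}$ memories, so the total failure probability is at most $e^{-D(n-2)/8}=o(1)$.

\item Fix a small fragment with $|E_Z|\ge15n$.
Then $E_Z\subseteq E(G)$ has probability at most $p^{15n}\le n^{-5n}$.
Apply Lemma \ref{lem:count} and a union bound. \qedhere
\end{enumerate}
\end{proof}

We now fix a graph $G$ with these properties.

\subsection{Bound on the Support of a Small Fragment}

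Our next step is to show that the walks certified by a small fragment use few edges in total.
For a numerical scheme this is not obvious, because the answers do not name any edges.
We regard each answer as a linear equation in the edge weights.
A small fragment cannot state many independent true equations about random weights, and a dependent equation involves no new edges.

\begin{lemma}[Small Support] \label{lem:support}
The weights of $G$ can be chosen so that the resulting memory $\mu$ has the following property.
For each small fragment $Z\subseteq\mu$, there is a subgraph $H\subseteq G$ with at most $15tn$ edges in which every pair of $R(Z)$ is joined by a walk of at most $t$ edges.
\end{lemma}
\begin{proof}
For a path scheme, let $H$ have edge set $E_Z$.
This is a subgraph of $G$ by soundness, and it has fewer than $15n$ edges by Lemma \ref{lem:graph}(4).

For a numerical scheme, choose the weights independently and uniformly from $\{W,\dots,W+B-1\}$.
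Call a walk \emph{short} if it has between $1$ and $t$ edges.
Since $2\le\Delta\le x$ and $x^t\le n^2$, the number of short walks in $G$ is at most
$$\sum_{\ell=1}^t n\Delta^\ell\le 2n\Delta^t\le 2n^3.$$
For a walk $\pi$, let $a_\pi\in\mathbb{R}^{E(G)}$ record how many times $\pi$ traverses each edge, in either direction.
The weight of $\pi$ is $\langle a_\pi,\omega\rangle$.

Fix any small fragment $Z$.
Also fix short walks $\pi_1,\dots,\pi_{5n}$ whose vectors are linearly independent, where $\pi_i$ joins a pair $\{u_i,v_i\}\in R(Z)$.
Consider the event
\begin{equation} \label{eq:system}
\langle a_{\pi_i},\omega\rangle=\ans_Z(u_i,v_i)\qquad\text{for all } 1\le i\le 5n.
\end{equation}
The right-hand sides are fixed numbers, and the coefficient matrix has $5n$ columns that form a nonsingular submatrix.
Once the weights outside these columns are revealed, at most one choice of the remaining weights satisfies \eqref{eq:system}.
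So the event has probability at most $B^{-5n}$.
By Lemma \ref{lem:count}, the probability that it occurs for any choice of the fragment and the walks is at most
$$n^{4n}\cdot(2n^3)^{5n}\cdot(2n^4)^{-5n}=n^{-n}<1.$$
Fix weights for which none of these events occurs, and let $\mu$ be the resulting memory.

Now let $Z\subseteq\mu$ be small.
By soundness, for each $\{u,v\}\in R(Z)$ we can select a $u\leadsto v$ walk of weight $\ans_Z(u,v)$.
This weight is less than $(t+1)W$, so the walk is short.
Take a maximal subfamily of the selected walks with linearly independent vectors, and let $H$ be their union.
By the choice of weights the subfamily has fewer than $5n$ members, so $|E(H)|\le5tn$.
The vector of every selected walk is a linear combination of vectors that vanish outside $E(H)$.
Thus every selected walk lies in $H$.
\end{proof}

\subsection{Counting Walks in Sparse Subgraphs}

The graph $G$ has about $nD^t$ walks of length $t$.
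We next show that a subgraph of the size given by Lemma \ref{lem:support} has only about $nD^{t/2}$.

\begin{lemma}[Density to Eigenvalues] \label{lem:norm}
Let $H$ be a graph on $[n]$ such that $e_H(X,Y)\le\gamma\sqrt{|X||Y|}$ for all node sets $X,Y$.
Then its adjacency matrix $A$ has operator norm $\|A\|\le\gamma(1+\ln n)$.
\end{lemma}
\begin{proof}
Since $A$ is symmetric and nonnegative, we have $\|A\|=y^\top Ay$ for some nonnegative unit vector $y$.
Relabel the nodes so that $y_1\ge\dots\ge y_n$, and put $y_{n+1}:=0$.
Then $y=\sum_i(y_i-y_{i+1})\mathbf{1}_{\{1,\dots,i\}}$ with nonnegative coefficients, and so
$$y^\top Ay\le\gamma\left(\sum_{i=1}^n(y_i-y_{i+1})\sqrt i\right)^2=\gamma\left(\sum_{i=1}^n y_i\left(\sqrt i-\sqrt{i-1}\right)\right)^2\le\gamma\sum_{i=1}^n\frac1i.$$
The last step uses Cauchy--Schwarz and $\sqrt i-\sqrt{i-1}\le1/\sqrt i$.
\end{proof}

\begin{lemma}[Few Short Walks] \label{lem:walks}
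In any subgraph $H\subseteq G$ with at most $15tn$ edges, at most $nx^{t/2}/20$ unordered pairs of distinct nodes are joined by a walk of at most $t$ edges.
\end{lemma}
\begin{proof}
Let $X,Y$ be node sets with sizes $a\le b$, in some order.
The size of $H$ and Lemma \ref{lem:graph}(1),(2) give three upper bounds on $e_H(X,Y)$, which we combine:
\begin{align*}
e_H(X,Y)&\le\min\big\{30tn,\ \Delta a,\ 12pab+16b\ln n\big\}\\
&\le\min\{30tn,\ 12pab\}+\min\{\Delta a,\ 16b\ln n\}\\
&\le\left(\sqrt{360tD}+\sqrt{16\Delta\ln n}\right)\sqrt{ab}\\
&\le 31\sqrt D\,\ln n\cdot\sqrt{ab}.
\end{align*}
The third line bounds each minimum by a geometric mean, and the last uses $t\le\ln n$ and $\Delta=9D\ln n$.
By Lemma \ref{lem:norm}, the adjacency matrix $A$ of $H$ satisfies
$$\|A\|\le\lambda:=64\sqrt D\,\ln^2n=\frac{\sqrt x}{20}.$$
Each pair in the statement contributes at least two walks, one in each direction.
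Since $\lambda\ge2$, the number of these pairs is at most
$$\frac12\sum_{\ell=1}^t\mathbf{1}^\top A^\ell\mathbf{1}\le\frac n2\sum_{\ell=1}^t\lambda^\ell\le n\lambda^t\le\frac{nx^{t/2}}{20},$$
as claimed.
\end{proof}

\subsection{Proof Wrapup}

The last two subsections bound the number of pairs that a small fragment can cover.
Cell sampling gives a bound in the other direction.

\begin{lemma}[Cell Sampling] \label{lem:sample}
Every memory $\mu$ contains a small fragment $Z$ with $|R(Z)|\ge|R(\mu)|/(2D^\tau)$.
\end{lemma}
\begin{proof}
Put each cell of $\mu$ in $Z$ independently with probability $1/D$.
Any pair in $R(\mu)$ is covered by some $\sigma\subseteq\mu$ with at most $\tau$ cells, and $\Pr[\sigma\subseteq Z]\ge D^{-\tau}$.
The number of sampled cells outside $\sigma$ is independent of this event.
By Markov's inequality, it is at most $2S/D$ with probability at least $1/2$.
So with probability at least $1/(2D^\tau)$, the fragment $Z$ is small and covers the pair.
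Summing over the pairs gives
$$\mathbb{E}\big[\,|R(Z)|\cdot\mathbf{1}[Z\text{ is small}]\,\big]\ge\frac{|R(\mu)|}{2D^\tau},$$
which implies the lemma.
\end{proof}

The following statement contains Theorem \ref{thm:main}.

\begin{theorem} \label{thm:cert}
For all sufficiently large $n$, every certificate scheme of either type with $\tau w\le n$ satisfies
$$Sw>\frac{nD}{8}=\Omega\left(\frac{n^{1+2/(t+2\tau)}}{\log^4n}\right).$$
\end{theorem}
\begin{proof}
We have already treated the case $D<1$, so suppose that \eqref{eq:assume} holds.
Take $G$ from Lemma \ref{lem:graph}, and take its weights and memory $\mu$ from Lemma \ref{lem:support}.
By \eqref{eq:edgescovered} and Lemma \ref{lem:graph}(3), we have $|R(\mu)|>n(n-1)/4$.
Let $Z\subseteq\mu$ be the small fragment given by Lemma \ref{lem:sample}.
Applying Lemmas \ref{lem:support} and \ref{lem:walks} to $Z$, we get
$$\frac{n(n-1)}{8D^\tau}<|R(Z)|\le\frac{nx^{t/2}}{20}.$$
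Since $D\le x$ and $x^{\tau+t/2}=n$, this gives $(n-1)/8<n/20$, a contradiction.
\end{proof}

It remains to express the three applications as certificate schemes.

\begin{proof}[Proof of Corollary \ref{cor:apps}]
Let $t:=2k-1$, and note that $2/(t+2\tau)\ge1/(k+\tau)$.
In parts 1 and 3 we may assume $\beta\le\ln n$, since otherwise the claims follow from the bound $n-1$ forced by connectivity.
The condition $\tau w\le n$ then holds in both parts.
\begin{enumerate}
\item Suppose that $m$ edges suffice for every $n$-point metric.
Given a graph with weights in $\{1,\dots,n^5\}$, take its shortest path metric, with distance $2tn^6$ between nodes in different components.
Take a $\beta$-hop $t$-spanner of this metric with at most $m$ edges.
Discard its edges between components, which are too long to lie on the path for any edge of the graph.
Store the endpoints and length of each remaining edge in one cell of $w=O(\log n)$ bits, and leave unused cells blank.
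The verifier accepts at most $\beta$ cells if they form a $u\leadsto v$ path, and outputs their total length.
Each stored length is the weight of a path in the input graph, so this is a numerical scheme with $S=m$ and $\tau=\beta$.
Apply Theorem \ref{thm:cert}.

\item Suppose that all labels have at most $s$ bits.
We may assume $2(s+1)\le n$, as otherwise the claim is immediate.
Store each label, padded unambiguously, in its own cell.
This gives a numerical scheme with $S=n$, $w=s+1$, and $\tau=2$.
Apply Theorem \ref{thm:cert}.

\item Suppose that $m$ nodes in total suffice for every $n$-node weighted graph.
Decompose each tree recursively at centroids.
For each node of the tree and each of its $O(\log n)$ centroid ancestors, store the two nodes and their tree distance in a cell of $O(\log n)$ bits.
A tree path splits into at most two stored paths at the first centroid chosen on it.
The verifier accepts at most $2\beta$ cells if their pairs contain a $u\leadsto v$ path, and outputs the least total stored length of such a path.
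This is a numerical scheme with $S=O(m\log n)$ and $\tau=2\beta$.
Apply Theorem \ref{thm:cert}. \qedhere
\end{enumerate}
\end{proof}

\end{document}
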